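\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\title[Robustly discrete distorted free groups]{Robustly discrete free groups which are not quasi-isometrically embedded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle

\begin{abstract}
For infinitely many $n$ we construct an open set of representations of a finitely generated free group into $\SL_n(\C)$, containing real ones, all of which are discrete and faithful and none of which is a quasi-isometric embedding. Hence Sullivan's structural stability theorem and the density theorem for Kleinian groups fail for free groups in $\SL_n(\C)$. We deduce that free groups have robust quasi-isometric embeddings into $\SL_n(\mathbf K)\times\SL_n(\mathbf K)$, for $\mathbf K=\R$ and $\C$, which are not limits of Anosov representations.
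\end{abstract}

\section{Introduction}

A representation of a finitely generated group into a semisimple Lie group is \emph{robustly discrete and faithful} if it has a neighborhood of discrete and faithful representations. It is a \emph{robust quasi-isometric embedding} if it has a neighborhood of quasi-isometric embeddings. Anosov representations \cite{Labourie,GW} have both properties. Sullivan \cite{Sullivan} proved a converse in $\mathsf{PSL}_2(\C)$. In particular, a robustly faithful non-abelian free group there is a Schottky group. By the density theorem \cite{NS,Ohshika}, every finitely generated free Kleinian group is also a limit of Schottky groups. Potrie \cite[Q.5]{Potrie} and Kassel \cite{Kassel} asked whether Sullivan's theorem survives in higher rank, with Anosov representations in the role of convex cocompact ones.

The counterexamples in the literature rely on relations in the group, or on the arithmetic of the field. They come from Coxeter groups \cite{DGKLM}, from free products of superrigid lattices \cite{Tso24}, and, in recent work of Tsouvalas \cite{Tso26}, from virtually free groups with torsion and from free groups over nonarchimedean fields. The basic case of a free group in a real or complex Lie group is posed by Carvajales--Lessa--Potrie \cite[Problem 1]{CPL} for robust quasi-isometric embeddings, and is recorded as open in \cite{Tso26}. The answer is positive for products of copies of $\SL_2(\R)$ and $\SL_2(\C)$, and for reducible representations into $\SL_3(\R)$ \cite{CPL}.

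A free group has no rigid subgroups. Over $\C$, moreover, no element can keep two eigenvalues of equal modulus on an open set of representations. Nevertheless Sullivan's theorem fails for free groups, and robust discreteness does not even imply undistortion.

\begin{theorem}\label{main}
Let $m\geq 27$ be odd and $n=m(m+1)/2$. There are a non-abelian free group $F$ of finite rank, a representation $\rho:F\to\SL_n(\R)$ and an open neighborhood $\Omega$ of $\rho$ in $\Hom(F,\SL_n(\C))$ such that:
\begin{enumerate}
\item every representation in $\Omega$ is discrete and faithful;
\item no representation in $\Omega$ is a quasi-isometric embedding. In particular, none is a limit of Anosov representations.
\end{enumerate}
\end{theorem}

Theorem \ref{main} answers the question of Potrie and Kassel on robustly discrete representations negatively for free groups, in $\SL_n(\R)$ and in $\SL_n(\C)$. Our second result gives a negative answer to \cite[Problem 1]{CPL} in a split group and in a complex group. It shows that the theorem of \cite{CPL} on products of copies of $\SL_2$ does not extend to $\SL_n$.

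\begin{theorem}\label{product}
Let $n$ and $F$ be as in Theorem \ref{main}, and let $\mathbf K=\R$ or $\C$. There is a robust quasi-isometric embedding $F\to\SL_n(\mathbf K)\times\SL_n(\mathbf K)$ which is not a limit of representations that are Anosov with respect to proper parabolic subgroups.
\end{theorem}

The rank of $F$ is very large. Our method says nothing about small $n$, nor about robust quasi-isometric embeddings into a single $\SL_n$.

The group $F$ is the base of a hyperbolic ascending HNN extension $\Pi=\langle F,t\mid t\gamma t^{-1}=\phi(\gamma)\rangle$, and $\rho$ extends to an Anosov representation of $\Pi$. We arrange that $[\rho]$ lies on an \emph{attracting} manifold of fixed points of $\phi$ in the character variety of $F$. A small deformation of $\rho$ then stays small along the whole geometrically infinite end of $F$, and a local-to-global argument shows that it is discrete. For the monodromy of a fibered hyperbolic $3$-manifold the corresponding fixed point is a saddle \cite{McMullen}. An endomorphism which is not onto need not preserve volume, and we use this freedom to make its Fox derivatives cancel.

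Linear ascending HNN extensions of free groups appear in \cite{CD}, and Anosov representations of hyperbolic groups are built by cubulation in \cite{DFWZ} and by combination in \cite{DT}. We need control of the derivative of $\phi$, so we build $\Pi$ and $\rho$ by hand. The construction borrows bending \cite{JM}, Prouhet's identity, and the idea of absorbers from extremal combinatorics \cite{RRS}.

\subsection*{Organization of the paper}
Section \ref{prelim} fixes notation. Section \ref{routes} constructs the relators of $\Pi$, and Section \ref{complex} defines $\Pi$, $F$ and $\rho$. Section \ref{anosov} shows that $\rho$ is Anosov on $\Pi$. Theorems \ref{main} and \ref{product} are proved in Sections \ref{proofmain} and \ref{proofproduct}. Two algebraic lemmas are proved in the appendix.

\section{Preliminaries}\label{prelim}

\subsection{Anosov representations}
Write $\sigma_1\geq\sigma_2\geq\cdots$ for singular values. A representation $\rho$ of a finitely generated group $\Gamma$ is \emph{$1$-Anosov} if $\frac{\sigma_1}{\sigma_2}(\rho(\gamma))\geq ce^{c|\gamma|}$ for some $c>0$ and all $\gamma$. Then $\Gamma$ is hyperbolic and there are transverse limit maps $\xi,\xi^*$ from $\partial\Gamma$ to lines of vectors and of covectors. If $\gamma_k\to x$ and $\gamma_k^{-1}\to y$, then $\rho(\gamma_k)$ converges projectively to $\xi(x)\otimes\xi^*(y)$; see \cite{BPS,KLP}. We use the following form of the stability of dominated sequences of matrices \cite{BG}, \cite[\S2]{BPS}. It is also the local-to-global principle of \cite{KLP}.

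\begin{lemma}\label{LG}
Let $\rho:\Gamma\to\SL_n(\C)$ be $1$-Anosov and $A\geq1$. There are $\delta,c>0$ such that, if $x_0,\dots,x_k$ is an $A$-quasi-geodesic in $\Gamma$ and $\|g_j-\rho(x_{j-1}^{-1}x_j)\|<\delta$ for all $j$, then $\frac{\sigma_1}{\sigma_2}(g_1\cdots g_k)\geq ce^{ck}$.
\end{lemma}

\subsection{Coordinates}
Let $m=2r+5$ with $r\geq11$, and let $E=\Sym^2\R^m$, so that $\dim E=n$. We regard $\SL_m(\R)$ as a subgroup of $\SL(E)$. Let $V=\mathfrak{sl}(E)$, and write the adjoint action as multiplication. Under $\SL_m$ we have $V=V_1\oplus V_2$, where $V_1,V_2$ are non-trivial, non-isomorphic and absolutely irreducible.

A set $I$ of indices also denotes its coordinate subspace, and $\SL(I)$ acts trivially on the other coordinates. Write $\{1,\dots,m\}=A^+\sqcup A^-\sqcup R$ with $|A^\pm|=r$ and $|R|=5$. Choose four-element subsets $U_1^\pm\subset A^\pm$ and $U_0\subset R$, and let $R=U_0\cup\{p_0\}$. Put
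\[U^\pm=U_1^\pm\cup U_0,\qquad W^\pm=\{1,\dots,m\}\smallsetminus U^\pm,\qquad C=(A^+\smallsetminus U_1^+)\cup(A^-\smallsetminus U_1^-).\]
Thus $A^\mp\cup C\subset W^\pm$. Assume $1,2\in C$ and let $a=\operatorname{diag}(2,\frac12,1,\dots,1)$. Denote elementary matrices by $\mathsf e_{pq}(x)$. Let $\mathcal M^\pm$ consist of the identity and the matrices $\mathsf e_{pp_0}(1)$, $\mathsf e_{p_0p}(1)$ with $p\in W^\pm\smallsetminus\{p_0\}$. This set generates $\SL(W^\pm,\Z)$. Let $V^\pm\subset V$ be the fixed space of $\SL(W^\pm)$.

In $U^\pm=U_1^\pm\oplus U_0$ and in its dual, take $X^\pm=\{(x,x)\}$ and $Y^\pm=\{(y,-y)\}$, so that $Y^\pm$ annihilates $X^\pm$. We drop the sign for a moment. Let $\mathbf v\in E$ and $\mathbf f\in E^*$ be the sums of the squares of bases of $X$ and $Y$. Then $\mathbf f(g\mathbf v)\geq0$ for $g\in\SL_m(\R)$, with equality only if $Y(gX)=0$. Choose $\mathbf w\in\Sym^2U$ and $\mathbf w^*\in\Sym^2U^*$ with $\mathbf f(\mathbf w)=\mathbf w^*(\mathbf v)=0$ and $\mathbf w^*(\mathbf w)=2$. Put $J=\mathbf v\otimes\mathbf w^*+\mathbf w\otimes\mathbf f$ and
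\begin{equation}\label{hinge}
c(\chi)=\exp(\chi J)=\mathrm{I}+\chi J+\chi^2\,\mathbf v\otimes\mathbf f,\qquad\chi\in\R.
\end{equation}
For $w\in\SL(W)$ we have $Jw=wJ=J$, so $c(\chi)$ commutes with $\SL(W)$.

\subsection{Labels}
Fix distinct primes $d_0,d_1,d_2>4^{6m^2}$. Let $\vartheta_j=2^{1/d_j}$ and $K_j=\Q(\vartheta_j)$. For $i\in\{1,2\}$ put $i'=3-i$. The Zariski topology on points over a number field is always that of the restriction of scalars to $\Q$.

An \emph{$I$-label} over $K_j$ is a product $\prod\mathsf e_{pq}(\vartheta_j^k)^{t_{pqk}}$ over $p\neq q$ in $I$ and $0\leq k<d_j$, with integer exponents. The order of the factors is fixed once and for all, with the lower triangular ones first and those with the same $(p,q)$ adjacent. The matrix determines its exponents, and we identify a label with its exponent vector. Its \emph{coordinates} are the numbers $\sum_kt_{pqk}\vartheta_j^k$.

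A family of labels over $K_{i'}$ is \emph{generic} if the coordinates of any six of its members satisfy no non-trivial polynomial equation of degree at most $6m^2$ over $K_0K_i$. A matrix in $\SL_m(K_0K_i)$ is \emph{good} if it is not a zero of any non-zero polynomial function on $\SL_m$ of degree at most $m$ over $K_i$.

\begin{lemma}\label{generic}
\begin{enumerate}
\item The good matrices form a non-empty Zariski open set, invariant under $\SL_m(K_i)$ on both sides. Let $p$ be good, and let $x$, $y$, $g$ be a non-zero vector, a non-zero covector and a non-scalar matrix over $K_i$. Then $y(px)$, $y(p^{-1}x)$ and $y(p^{-1}gpx)$ are non-zero.
\item The tuples of new labels which extend a given finite generic family to a generic family form a non-empty Zariski open set.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{algebra}
Let $K\subset\R$ be a number field, and let $\mathcal A\subset\End(V)$ be the additive group generated by $\SL_m(K)$.
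\begin{enumerate}
\item $\mathcal A$ is a finite-dimensional $\Q$-algebra. Every non-empty Zariski open subset of $\SL_m(K)$ generates it additively.
\item $H_0(\SL_m(K),\mathcal A)=H_1(\SL_m(K),\mathcal A)=0$. Also $H^1(\Lambda,V)=0$ whenever $\SL_m(\mathcal O_K)\subset\Lambda\subset\SL_m(K)$.
\item The additive group generated by $\SL_m(\Z[\frac12])$ is dense in $\End(V_1)\oplus\End(V_2)$.
\end{enumerate}
\end{lemma}

Fix elementary matrices $z=z^\pm\neq1$ in $\SL(U^\pm,\Z)$. The \emph{alphabet} $S_j$, for $j=1,2$, is a finite set of distinct symbols, each with a value in $\SL_m(K_j)$ and a height. It consists of four copies of the set of all $\mathsf e_{pq}(\vartheta_j^k)$, a symbol $a$, and, for each sign, a symbol $z$, symbols $z\mu$ for $\mu\in\mathcal M^\pm$, and three symbols with value $z^{-2}$. The last three have heights $0,1,-1$, and all other symbols have height $0$. Put $D=10\max_j|S_j|$.

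The construction has two more parameters: an integer $L$, chosen large in Lemma \ref{pieces}, and a real number $\lambda$, chosen large after $L$. The choices in the next section depend on neither.

\section{Routes}\label{routes}

In this section $i\in\{1,2\}$ is fixed, $K=K_0K_i$, and labels are over $K_{i'}$.

\subsection{Arcs and links}
We define a graph $Q$ whose oriented edges carry holonomies in $\SL_m(K)$. For each $\mathsf k\in\SL(R,K)$ it has a \emph{link} with holonomy $\mathsf k$, from a positive to a negative vertex. The links are pairwise disjoint. The link $\ell_*$ with trivial holonomy has ends $o^+,o^-$. For each ordered pair of vertices of the same sign $\pm$, possibly equal, and each $\mu\in\mathcal M^\pm$, there is an \emph{arc} with holonomy $\mu$. An arc with equal ends and $\mu=1$ is a \emph{trivial loop}.

For $s\in S_i$, the graph $Q^s$ consists of two copies of $Q$ and one more link, the \emph{bridge}, which has trivial holonomy. The positive end of the bridge is a new vertex, added with all its arcs to the first copy. The negative end is added in the same way to the second copy.

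A \emph{route} is an edge path in which arcs and links alternate. Any edge path can be converted into a route by inserting trivial loops and backtracks along links. Given a starting \emph{position} in $\SL_m(K)$, we obtain the later positions of a path $\omega$ by multiplying on the right by the holonomies. The Fox derivative of $\omega$ is the $1$-chain $\partial\omega=\sum\pm p\,e$, with coefficients in $\mathcal A$. The sum runs over the edges $e$ crossed by $\omega$, the sign records the direction, and $p$ is the position at the initial vertex of the oriented edge $e$.

\begin{lemma}\label{base}
We can replace $Q$ by a finite union of links, with all arcs between their ends, so that the following holds. The holonomy group of $Q$ contains $\SL_m(\mathcal O_K[\frac12])$. There are a good matrix $\tau$, a $1$-chain $\eta$ in $Q$, and for each $s\in S_i$ a route $\pi_s$ in $Q^s$ from $o^+$ in the first copy to $o^+$ in the second, beginning and ending with arcs. When $\pi_s$ starts at $\tau$, all its positions are good, the last one is $s\tau$, and
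\[\partial\pi_s=s\eta''-\eta',\]
where $\eta',\eta''$ are the two copies of $\eta$.
\end{lemma}

\begin{proof}
We work first in the infinite graph, and fix any good $\tau$. The sets $\mathcal M^\pm$ and $\SL(R,\Z)$ generate $\SL_m(\Z)$. Every root group and coroot is conjugate into $\SL(R)$ under $\SL_m(\Z)$. So the holonomy group is $\SL_m(K)$.

An element $g$ of the big Bruhat cell is a product $g_1g_2\cdots$ of elements of fixed root groups and coroots, which depend regularly on $g$. Hence $g$ is the holonomy of a \emph{standard loop} at $o^+$ whose positions from $\tau$ lie in the sets $\tau g_1\cdots g_k\SL_m(\Z)$. We take it so that consecutive arcs meet only at $o^\pm$; then conversion into a route creates no new positions. The set $\mathcal U_\tau$ of those $\tau g$ for which all these positions are good is Zariski open and contains $\tau$. Pick a point of $\mathcal U_\tau\cap\mathcal U_{s\tau}$. Go to it from $\tau$ in the first copy, cross the bridge, and go from it to $s\tau$ in the second copy. This gives a route $\pi$ with good positions and the required ends.

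By Lemma \ref{algebra}(2), some chain $\eta$ in $Q$ has boundary $\tau\,o^+$. Then $\partial\pi-s\eta''+\eta'$ is a cycle. Since $H_1(\SL_m(K),\mathcal A)=0$, this cycle equals $\partial\mathsf r$ for a loop $\mathsf r$ at $o^+$ with trivial holonomy, started at the identity. By Lemma \ref{algebra}(1) we can write $-\frac12=\sum\pm p_j$ in $\mathcal A$, where $p_j\in\mathcal U_\tau$ and the converted loop $\mathsf r$ has good positions when started at $p_j$. Let $\omega_j$ be the standard loop from $\tau$ to $p_j$. Convert $\omega_j\mathsf r^{\pm1}\omega_j^{-1}$ into a route that begins with an arc and ends with $\ell_*^{-1}$. Do this twice, with opposite orientations of all the inserted loops. The product of the two routes has derivative $\pm2p_j\partial\mathsf r$. Placing all these products before $\pi$ gives $\pi_s$.

Only finitely many links were used. Keep these, together with links for finitely many elementary matrices which generate $\SL(R,\mathcal O_K[\frac12])$ \cite{BMS}.
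\end{proof}

\subsection{Decorations}
For an arc $b$ of sign $\pm$ with holonomy $\mu$, let $A_b$ be $A^\pm$ with the index involved in $\mu$ removed, if that index lies in $A^\pm$. Then $\SL(A_b)$ commutes with $\mu$, we have $U_1^\pm\subset A_b$, and $|A_b|\geq r-1$.

A \emph{decoration} of a route $b_0\ell_0b_1\ell_1\cdots b_N$ assigns an $A_{b_k}$-label $\alpha_k$ to each $b_k$, and two $C$-labels $\gamma_k,\kappa_k$ to each $\ell_k$. Put $u_k=\gamma_ka^L\kappa_k$. Let $\mu_k$ be the holonomy of $b_k$ in the direction of travel. Each interior arc gets the new holonomy
\begin{equation}\label{arc}
\hat b_k=u_{k-1}^{-1}\,\alpha_{k-1}^{-1}\,\mu_k\,\alpha_{k+1}\,u_k\in\SL(W^\pm).
\end{equation}
Links keep their holonomy, which commutes with all labels and with $a$. Suppose that $p$ is the position at one end of $\ell_k$. Its \emph{decorated position} there is $p\,\alpha_k\alpha_{k+1}u_k$. Since $\alpha_k$ commutes with $\mu_k$ and with $\alpha_{k\pm1}$, successive decorated positions differ exactly by the new holonomies.

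A \emph{test} $\Theta$ assigns to each link a vector of $V$. To each oriented arc it assigns a $V$-valued polynomial, of degree at most $D$, in the exponents of the six labels in (\ref{arc}). The \emph{weight} of a decorated route is $\sum\pm g\,\Theta(e)$, summed over the edges strictly between its first and last links. Here $g$ is the decorated position at the initial vertex of the oriented edge $e$. A \emph{state} is a consecutive triple (arc, link, arc), together with its labels and its position. A \emph{detour} is a closed route with trivial holonomy.

The next lemma makes all labels generic without changing the weight.

\begin{lemma}\label{absorb}
Let $P$ be a decorated route with at least three links, whose first and last arcs are trivial loops. Suppose that the labels of its two end states belong to a finite generic family. Let $P_0$ be obtained by inserting detours into the underlying route, away from the end states. Then there is a decorated route $P'$, obtained from $P_0$ by inserting further detours, such that:
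\begin{enumerate}
\item $P'$ has the same end states as $P$, and has only positions that occur in $P_0$;
\item its other labels are new, and extend the given family to a generic family;
\item $P'$ and $P$ have the same weight, for every test and every $L$.
\end{enumerate}
The labels on the given detours may be taken in any non-empty Zariski open set.
\end{lemma}

\begin{proof}
In this proof, add to the weight half of the terms of the first and last links, and call the result $w$. Then $w$ is additive when routes are concatenated along a common state, and $w(\bar P)=-w(P)$ for the reverse route $\bar P$. Each of its terms is a polynomial in the exponents, of degree at most some $D'=D'(D,m)$.

Expanding $\prod_{k=0}^{6D'}(1-x^{2^k})$ gives Prouhet's identity: there are $j_0$ and signs $\epsilon_j$ with
\begin{equation}\label{prouhet}
\sum_{j=1}^{j_0}\epsilon_j\Delta(j)=\Delta(0)\qquad\text{for every polynomial $\Delta$ of degree at most $6D'$.}
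\end{equation}
Insert into $P_0$ a long zigzag, which goes back and forth along one interior link and turns by trivial loops. Let $I$ be a segment of it with four arcs. Arrange that the zigzag contains disjoint copies $I(1),\dots,I(j_0)$ of $I$, where $I(j)$ is traversed backwards when $\epsilon_j=-1$. For each label of $I$ choose a curve of exponent vectors $\mathbf t(j)=\mathbf t_1j+\dots+\mathbf t_6j^6$, and decorate $I(j)$ with the values at $j$. Any six values with $j\neq0$ depend surjectively, over $\Q$, on $\mathbf t_1,\dots,\mathbf t_6$. So by Lemma \ref{generic}(2) we can choose these curves, and the remaining labels of $P_0$, so that the family stays generic.

Let $\mathsf x,\mathsf y$ be the end states. By zigzagging along the end links we get routes $N$ from $\mathsf y$ to its reverse $\bar{\mathsf y}$, and $N'$ from $\bar{\mathsf x}$ to $\mathsf x$, with no new positions. The route $\bar N$ again goes from $\mathsf y$ to $\bar{\mathsf y}$, and similarly for $\bar N'$. Let $P_1$ be $P_0$ with all labels outside the end states set to zero. The closed decorated route
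\[P\,N\,\bar P_0\,N'\,P_1\,\bar N\,\bar P_1\,\bar N'\]
has $w$ equal to $w(P)-w(P_0)$. It passes through the middle state of $I(0)$, the segment $I$ with zero labels. Splice it into $I(0)$ at that state, and call the result $H(0)$.

Now move every label of $H(0)$ along a curve of degree six through its present value. On the two end states, which share no label, use the curves of $I$. Elsewhere use new curves, chosen to keep the family generic. We obtain routes $H(j)$ with the same end states as $I(j)$. The difference $\Delta(j)=w(H(j))-w(I(j))$ is a polynomial of degree at most $6D'$, and $\Delta(0)=w(P)-w(P_0)$. Let $P'$ be obtained from $P_0$ by replacing each $I(j)$ with $H(j)$. By (\ref{prouhet}), $w(P')=w(P_0)+\Delta(0)=w(P)$.
\end{proof}

\subsection{The relators}
Let $\mathsf k_\ell$ be the holonomy of a link $\ell$. Let $\mathcal N$ be the space of functions $\ell\mapsto\zeta^+-\mathsf k_\ell\zeta^-$ on the links of $Q$, where $\zeta^\pm\in V^\pm$.

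\begin{proposition}\label{relators}
There are decorated routes $P_s$ in $Q^s$ for $s\in S_i$, and decorated routes $P_\ell$ for each link $\ell$ of $Q$ (in $Q$) and each bridge $\ell$ (in its $Q^s$), with the following properties.
\begin{enumerate}
\item All $P_s$ begin with one state $(b_0,\ell_*^{-1},b_1)$ in the first copy, and end with its reverse in the second copy. Each $P_\ell$ begins and ends with one state $(b_0,\ell,b_1)$. Here $b_0,b_1$ are trivial loops. Apart from these repetitions, the labels of all the routes form a generic family.
\item $P_s$ runs from $\tau$ to $s\tau$ through good positions. Its weight is $s\Psi(\Theta'')-\Psi(\Theta')$, where $\Theta',\Theta''$ are the restrictions of the test to the two copies of $Q$, and the linear map $\Psi$ does not depend on $s$.
\item For tests vanishing on arcs, write the weight of $P_\ell$ as $-g_\ell(\mathsf A\Theta)(\ell)$, where $g_\ell$ is the decorated position of its first link. On the links of $Q$, the powers of $\mathsf A$ converge to a projection onto $\mathcal N$. For a bridge $\ell$, the coefficient of $\Theta(\ell)$ in $(\mathsf A\Theta)(\ell)$ has spectral radius less than $1$.
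\item Each route has at least nine interior links. Each route in a graph $Q^s$ crosses the bridge at least nine times in its interior.
\item The interior arcs of the routes connect all vertices of a given sign. For all large $L$, the matrices (\ref{arc}) of certain loops at $o^\pm$, none of them adjacent to the first or last link of a route, have common fixed space $V^\pm$.
\end{enumerate}
\end{proposition}

\begin{proof}
First choose generic labels for all the end states. We describe routes with properties (2) and (3), and then apply Lemma \ref{absorb} to them one after another.

For $P_s$ take $b_0\ell_*^{-1}b_1\ell_*b_2\ell_*^{-1}$, where $b_2$ is a trivial loop. Continue with $\pi_s$, and finish with the reverse of this prefix in the second copy. Give all labels outside the end states the value zero. The prefix and the suffix contribute an expression of the form in (2). The route $\pi_s$ contributes the value of $\partial\pi_s$ on the cochain $a^L\Theta$, with the polynomials evaluated at zero. This has the same form, by Lemma \ref{base}.

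For $P_\ell$, let $\alpha_0,\alpha_1,u_\ell$ come from its end state, and take
\[b_0\,\ell\,b_1\,\ell^{-1}\,b_2\,\ell\;\omega\;\ell^{-1}\,b_0\,\ell\,b_1 .\]
Here $b_2$ is a trivial loop labelled $\alpha_0$, and $\omega$ is a detour whose arcs have zero labels. Every occurrence of a link $\ell'$ carries the labels of $u_{\ell'}$. In the coordinates $\bar\Theta(\ell')=u_{\ell'}\Theta(\ell')$ we get
\[(\mathsf A\bar\Theta)(\ell)=\bar\Theta(\ell)-(\alpha_0\alpha_1)^{-1}\partial\omega(\bar\Theta).\]
This does not depend on $L$, and the change of coordinates fixes $\mathcal N$ pointwise.

Suppose that $\ell$ lies in $Q$. The maps $\partial\omega$ form a module over the additive span of the holonomy group. By Lemma \ref{algebra}(3), their closure consists of all maps that respect $V_1\oplus V_2$ and vanish on their common kernel. An element of that kernel, extended by zero on arcs, defines a cocycle of the holonomy group. By Lemma \ref{algebra}(2) it is the coboundary of a $0$-cochain. Since the coboundary vanishes on arcs, the $0$-cochain is a constant in $V^\pm$ on the vertices of each sign. So the kernel is $\mathcal N$. We can therefore make $\mathsf A$ as close as we like to a projection onto $\mathcal N$, while it remains the identity on $\mathcal N$. Its powers then converge to such a projection.

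For a bridge, apply the same argument in $Q^s$ to functions supported on the bridge. The kernel is now zero, because the holonomy group of $Q$ fixes no non-zero vector. So the coefficient in (3) can be made as small as we like.

Finally we choose the detours in Lemma \ref{absorb}. Zigzags give (4) without new positions. In one route $P_\ell$ we add detours through arcs from $o^\pm$ to every vertex of $Q$ of the same sign, and through all the loops at $o^\pm$. The condition on fixed spaces in (5) is Zariski open in the labels and in $2^L$, and it holds for zero labels and $L=0$. Choose labels for which it holds at $L=0$. Then it holds for all but finitely many $L$.
\end{proof}

\section{The ascending HNN extension}\label{complex}

Carry out Section \ref{routes} for $i=1$ and $i=2$, obtaining graphs $Q_i$ and their routes.

\subsection{Walls}
Read each interior arc of the routes for $Q_i$ in its own orientation. Spell its matrix (\ref{arc}) in the alphabet $S_{i'}$ as
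\begin{equation}\label{word}
\big(\kappa^{-1}a^{-L}\gamma^{-1}\cdot z\cdot\alpha^{-1}\cdot z\mu\cdot\beta\big)\cdot z^{-2}\cdot\big(\kappa'^{-1}a^{-L}\gamma'^{-1}\big)^{-1}.
\end{equation}
Here $\kappa$, $\gamma$, $\alpha$, $\beta$ use the four different copies of the elementary matrices, and $\kappa',\gamma'$ use the same copies as $\kappa,\gamma$. The two bracketed words are the \emph{halves} of the arc. The symbol $z^{-2}$ has height $0$, with one exception: the first and last interior arcs of each $P_\ell$ get heights $-1$ and $+1$ in the direction of travel.

The \emph{wall} $T_{i'}^\pm$ is the following graph. Its \emph{feet} are the vertices of $Q_i$ of sign $\pm$ and the ends of bridges of sign $\pm$. At each foot attach the tree of initial segments of all halves that start there. For each arc, join the tips of its two halves by an edge with symbol $z^{-2}$.

Each wall is connected and contains a loop of height $1$. No vertex has two outgoing, or two incoming, edges with the same symbol. Paths between feet have values in $\SL(W^\pm)$. A half is a product of powers of distinct symbols in a fixed order. So a vertex $v$ is determined by the foot $p(v)$ of its tree and its exponent vector $\mathbf t(v)\in\Z^{S_{i'}}$. Define its two \emph{addresses} by
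\[\chi(v,\pm)=\lambda\big(\chi_{p(v),\pm}+\chi_0(\mathbf t(v))\big),\]
where the real numbers $\chi_{p,\pm}$ and the coefficients of the linear form $\chi_0$ are rationally independent. All addresses are non-zero and distinct.

\subsection{The complex}
For each wall $T=T_i^\pm$ we build a $2$-complex $B$, called a \emph{piece}. Start with a copy of $T$, the \emph{output page}. For each vertex $v$ of $T$ add copies of $T_{i'}^+$ and $T_{i'}^-$, the \emph{input pages} $(v,+)$ and $(v,-)$. Then add the following edges.
\begin{itemize}
\item For each $v$, the links of $Q_i$, joining the feet of $(v,+)$ to those of $(v,-)$. They have height $0$.
\item For each edge $e$ from $v$ to $v'$ with symbol $s$, the bridge of $Q_i^s$, going from $(v,+)$ to $(v',-)$. It has the height of $s$.
\item For each $v$, a \emph{vertical edge} from $v$ to the foot $o^+$ of $(v,+)$. It has height $-2$ and holonomy $\tau\alpha_0\alpha_1u_0$, the first decorated position of the routes $P_s$.
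\end{itemize}
The \emph{interior} of a route is the part strictly between its first and last links. For each link or bridge $\ell$ in $B$, attach a cell along $\ell$ followed by the interior of $P_\ell$. For each edge $e$ of $T$ with symbol $s$, attach a cell identifying $e$ with the interior of $P_s$, preceded and followed by the vertical edges at the ends of $e$. We call $\ell$, respectively $e$, the \emph{top} of the cell. Heights sum to zero around each cell, and holonomies multiply to the identity. So we have a representation $\rho_0:\pi_1B\to\SL_m(\R)$.

Let $\Sigma$ be obtained from the four pieces by identifying all pages which are copies of the same wall. Let $\Pi=\pi_1\Sigma$, and let $h:\Pi\to\Z$ be the height. Give output pages the address $0$. Multiply the holonomy of each link, bridge and vertical edge on the left by $c(\chi)^{-1}$ and on the right by $c(\chi')$, where $\chi,\chi'$ are the addresses of its initial and final pages and $c$ has the sign of the page. Since $c$ commutes with the matrices (\ref{arc}), these factors cancel around each cell. We obtain
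\[\rho:\Pi\to\SL(E)=\SL_n(\R).\]

\subsection{The free subgroup}
In the infinite cyclic cover of $\Sigma$, consider the subcomplex of cells all of whose vertices have height at least $0$. All sufficiently high vertices lie in one component $Z$ of it, and the upward shift maps $Z$ into itself. From now on bridges count as links.

\begin{proposition}\label{free}
The group $F=\pi_1Z$ is free of finite rank and injects into $\Pi$. There is $t\in\Pi$ with $h(t)=1$ such that $\phi(\gamma)=t\gamma t^{-1}$ maps $F$ into $F$ and is induced by the shift, and $\Pi$ is the ascending HNN extension of $\phi$. For a suitable invariant path metric, any two points of $\Pi^+=\bigcup_{k\geq0}Ft^k$ are joined by a geodesic which stays uniformly close to $\Pi^+$.
\end{proposition}

\begin{proof}
Order the edges of the cover by the height of their higher end. Break ties by putting vertical edges first, then edges of walls, then links. The top of a cell occurs once in its boundary and comes after all other edges of that boundary. Each non-vertical edge is the top of exactly one cell. Each vertex is the upper end of exactly one vertical edge. The heights in a cell vary by at most $3$. Hence $Z$ collapses onto its part of height at most $2$, and this finite complex collapses onto a graph. So $F$ is free of finite rank.

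A subpath of the boundary of a cell which contains two links contains a whole arc next to a link. The labels of the arc determine the route and the place in it, and the link then determines the cell. So a piece, in the sense of small cancellation theory, contains at most one link. By Proposition \ref{relators}(4), $\Sigma$ satisfies $C(9)$, and at least four links of each cell have an end at the lowest height of that cell.

By \cite[Theorem 9.4]{MW}, a reduced disc diagram is a point, a single cell or a ladder, or else it has at least three spurs or shells. A shell is a cell whose boundary lies on the boundary of the diagram except for at most three pieces. If the outer path of a shell lies in $Z$, then it reaches the lowest height of the shell, so the shell lies in $Z$. Induction on area shows that $\pi_1Z$ injects.

Let $\hat Z$ be the lift of $Z$ stabilized by $F$, and let $t$ be a lift of the shift with $t\hat Z\subset\hat Z$. Then $tFt^{-1}\subset F$ and $\ker h=\bigcup_kt^{-k}Ft^k$. Moreover $\hat Z$ is at finite Hausdorff distance from $\Pi^+$.

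Give links length $1$ and all other edges a very small length. Then a geodesic cannot contain the outer path of a shell. Given a geodesic with ends in $\hat Z$, choose a path in $\hat Z$ with the same ends and a diagram between the two, minimizing first the area and then the length of the path. Spurs and shells can occur only at the two ends. So the diagram is a point, a cell, or a ladder joining the ends, and the geodesic stays close to $\hat Z$.
\end{proof}

\section{The representation of $\Pi$ is Anosov}\label{anosov}

Call a lift of a page to the universal cover of a piece a \emph{sheet}. A sheet $\omega$ of sign $\pm$ determines subspaces $X_\omega,Y_\omega$, by transporting $X^\pm,Y^\pm$ from any of its feet using $\rho_0$.

\begin{lemma}\label{pieces}
For large $L$, each piece $B$ is homotopy equivalent to a graph in which the pages are immersed, and $\rho_0$ is $1$-Anosov on $\pi_1B$. Distinct sheets $\omega,\omega'$ have disjoint boundaries and satisfy $Y_\omega(X_{\omega'})\neq0$. If $x\in\partial\pi_1B\smallsetminus\partial\omega$, then $Y_\omega(\xi(x))\neq0$ and $\xi^*(x)(X_\omega)\neq0$.
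\end{lemma}

\begin{proof}
Let the output page be $T=T_i^\pm$.

\smallskip\noindent\emph{Step 1: the graph.}
Up to homotopy, each arc of an input page consists of two half-arcs which meet at a vertex, called a \emph{side}. The end arcs $b_1$ of the routes $P_s$ have one half-arc and their side in common. Collapse the links, and call the images of the feet \emph{hubs}. Fold together any two half-arcs which are adjacent to the same occurrence of a link in a route. Also fold the vertical edge at $v$ onto the common half-arc of $(v,+)$. The resulting edges are \emph{legs}.

These folds identify the sides of a cell to one vertex, a \emph{node}, and the last fold collapses the cell. If the top of the cell is an edge of $T$ from $v$ to $v'$, the last fold instead slides a half-arc across that edge; the last side then lies at $v'$ and the others at $v$. When $v$ lacks an outgoing or an incoming edge with symbol $s$, the corresponding arcs of the routes in $Q^s_i$ are still present in its pages. They form chains, broken at the missing bridge, which we call \emph{fragments}. Each fragment folds to a node. The initial and final fragments of $P_s$ fold to a vertex of $T$.

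Thus $B$ is homotopy equivalent to a graph consisting of $T$, nodes, hubs and legs. We add the common leg at $v$ to the page $(v,-)$, as a dead end which stops at a side $b_0$ located at $v$. Then every leg at a hub belongs to each input page through that hub. The pages are immersed, and distinct sheets have bounded intersection, because distinct sides do not share two legs.

\smallskip\noindent\emph{Step 2: passages.}
Let $p_k$ and $p_k'=p_k\mu_k$ be the positions before and after $b_k$. The side of $b_k$ has the frame $p_k\alpha_k$. The leg of $\ell_k$ has the frame $p_k'\alpha_k\alpha_{k+1}\gamma_k$, and from there to the hub its holonomy is $a^L\kappa_k$, up to the holonomy of the link.

A \emph{block} is the factor $a^{\pm L}$ of a leg, or a whole segment $a^{\pm L}$ of $T$. Its \emph{outer} end is the one next to $\kappa$, and the other end is \emph{inner}. An \emph{item} $O$ is an end of a block, a side, or an output sheet. It carries a pair $(X_O,Y_O)$. This pair is $(\R e_1,\R e_2^*)$ at an inner end, $(\R e_2,\R e_1^*)$ at an outer end, and $(X^\pm,Y^\pm)$ for a side or an output sheet.

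A \emph{passage} is a geodesic in the universal cover of the graph which joins two different items and contains no block. We exclude passages between a sheet and a block of that sheet. For an output sheet we start at the point where the geodesic leaves it. Let $M$ be the holonomy of the passage, from the frame of $O$ to the frame of $O'$.

\begin{claim}\label{passage}
There is $\varepsilon>0$, independent of $L$, such that $\|Y_OMX_{O'}\|\geq\varepsilon\|M\|$ for every passage.
\end{claim}

\begin{proof}
We first show that the pairing is non-zero. By genericity of the labels, it is enough to show that it is non-zero as a polynomial in their coordinates.

(a) Between two outer ends at a hub, or at a foot of $T$, the pairing is $e_1^*(\kappa\kappa'^{-1}e_2)$. This is a non-zero polynomial.

(b) Suppose that $O,O'$ are sides or inner ends of legs, with frames $g_O,g_{O'}$. Then $M=g_O^{-1}g\,g_{O'}$, where $g\in\SL_m(K_i)$ is the value of a path in $T$, or $g=1$. Call $\alpha_k$ the \emph{own label} of a side, and $\gamma_k$ that of a leg. Assume first that neither own label occurs in the frame of the other item, and set all remaining labels to zero. As the own label varies, $\gamma_ke_1$ spans $C$, and $\alpha_kX^\pm$ spans $A_{b_k}\oplus U_0$. The same holds for covectors. These spaces have dimensions $2r-8$ and at least $r+3$, and both numbers exceed $m/2$. So no invertible matrix makes the pairing vanish identically. This argument, applied to the routes for $Q_{i'}$, also covers two inner ends of segments of $T$.

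(c) Otherwise $O$ and $O'$ are copies of the same item of a route, or of a side and an adjacent leg. A passage joins such copies only along $T$, so the route is some $P_s$. By Proposition \ref{relators}(4), the initial and final fragments of $P_s$ contain no such pair, except for the items common to all the routes $P_s$. We may therefore measure both frames from the same end of the route; for the common items and the legs adjacent to them, we measure from the vertex of $T$ at which they sit. Then $g$ is the value of a non-trivial reduced path in $T$, which differs from the passage by at most one edge at each end. With zero labels, the pairing is $y(p^{-1}gpx)$ for a good $p$ and non-zero rational $x,y$. By Lemma \ref{generic}(1), and since $m$ is odd, it remains to see that $g\neq1$.

If the path meets two segments $a^{\pm L}$, then it begins and ends in them. So $g=a^jg_1a^{j'}$, where $g_1$ has a non-zero off-diagonal entry by (a) or (b). If the path meets one segment, then $g$ is not integral, because all other symbols are integral. If it meets none, then it lies either in a tree of words $\kappa^{-1}$, or in the part of (\ref{word}) between the powers of $a$. In the second case, vertices with the same component in $\langle z\rangle\subset\SL(U^\pm)$ lie on the word $\alpha^{-1}$, on the tree of words $\beta$, or on the words $\gamma$. Different words $\gamma$ lie in different cosets of $\SL(C)$, by genericity. Within each of these paths or trees, distinct vertices have distinct values, because a label determines its exponents. Hence $g\neq1$.

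(d) Suppose that exactly one item belongs to $T$. With zero labels the pairing is $y(px)$ or $y(p^{-1}x)$, where $p$ is good and $x,y$ are non-zero and defined over $K_i$. It is non-zero by Lemma \ref{generic}(1).

We turn to uniformity. As $L$ varies, the matrices of passages have the form $g_0a^jg_1a^{j'}g_2$, with $g_0,g_1,g_2$ in a fixed finite set. When $|j|$ or $|j'|$ tends to infinity, the normalized power of $a$ tends to $e_1\otimes e_1^*$ or $e_2\otimes e_2^*$. The limiting pairing is then a product of pairings of types (a), (b) and (d), so it is non-zero. The claim follows by compactness.
\end{proof}

\noindent\emph{Step 3: ping-pong.}
Consider a geodesic between two items, with holonomy $M=M_0a^{\pm L}M_1\cdots a^{\pm L}M_k$, where the $M_j$ are passages. Take $L$ large. By the claim and induction from the right, each factor $a^{\pm L}$ brings a suitable vector of $X_{O'}$ within angle $O(2^{-L})$ of its attracting line. Moreover
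\[\|Y_OMX_{O'}\|\geq(\varepsilon/2)^{k+1}2^{Lk}\prod_j\|M_j\|,\qquad\|\wedge^2M\|\leq2^{Lk}\prod_j\|M_j\|^2.\]
So $\frac{\sigma_1}{\sigma_2}(M)$ grows exponentially in $k$. For fixed $L$ the passages have bounded length, and hence $\rho_0$ is $1$-Anosov.

A geodesic can leave an input sheet only at a side. Two sheets which meet are joined by a passage, and two disjoint sheets are joined by a geodesic as above. This gives $Y_\omega(X_{\omega'})\neq0$. Now take a ray which leaves $\omega$ and tends to $x$. Then $\xi(x)$ is the image under $M_0$ of a line within $O(2^{-L})$ of the attracting line of the first block. So $Y_\omega(\xi(x))\neq0$, by the claim. The transposed estimate for the reversed ray gives $\xi^*(x)(X_\omega)\neq0$.
\end{proof}

Fix $L$ so that Lemma \ref{pieces} and Proposition \ref{relators}(5) hold.

\begin{proposition}\label{Anosov}
For large $\lambda$, the representation $\rho:\Pi\to\SL(E)$ is $1$-Anosov.
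\end{proposition}

\begin{proof}
On $E$, the pieces are $1$-Anosov with limit maps $\xi^2$ and $\xi^{*2}$, which we regard as rays of squares. Each sheet has a vector $\mathbf v_\omega$ and a covector $\mathbf f_\omega$. All pairings among these objects are sums of squares, so the pairings in Lemma \ref{pieces} become positive.

Choose a base foot in each wall. There is $R_0$ such that the projection of any sheet to another sheet $\omega$ lies within $R_0$ of some lift of the base foot of $\omega$. For a wall $T$, consider all sheets $\omega$ over pages of $T$ and all lifts $p\in\omega$ of the base foot. For each sheet $\omega'\neq\omega$ that projects within $R_0$ of $p$, write $\mathbf v_{\omega'}$ and $\xi^2(\partial\omega')$ in the frame of $p$. Let $\mathcal K_T$ be the closed convex cone generated by all these rays.

The generating rays accumulate only at rays $\xi^2(x)$ with $x\notin\partial\omega$. By Lemma \ref{pieces}, transversality and compactness, $\mathbf f$ and the unit covectors in $\xi^{*2}(\partial\omega)$ are at least $c_0\|\cdot\|$ on $\mathcal K_T$, for some $c_0>0$. The same holds on $\mathcal K_T^\delta$, the cone over the $\delta$-neighborhood of $\mathcal K_T\cap\{\mathbf f=1\}$ in $\{\mathbf f=1\}$, for a small fixed $\delta$.

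The group $\Pi$ is the fundamental group of a graph of groups, with a vertex for each piece and each wall, and an edge for each page. By the normal form, $\rho(\gamma)$ differs by factors from a finite set from a product $G_1\cdots G_k$ of matrices
\[G=g\,c(\chi)\,w .\]
Here $g$ is the holonomy in a piece from a base point of a sheet $\omega$ to a base point of a different sheet $\omega'$, each within $R_0$ of the projection of the other sheet. If $T,T'$ are the walls under $\omega,\omega'$, then $w\in\rho(\pi_1T')$, and $\chi$ is the difference of the addresses of two different pages of $T'$. Thus $|\chi|\geq c_1\lambda$ with $c_1>0$.

Let $\mathcal C$ be the convex cone generated by $\mathbf v_{\omega'}$ and $\xi^2(\partial\omega')$. Then $g\mathcal C\subset\mathcal K_T$. Also $\|g\mathbf x\|\geq c_2\|g\|\|\mathbf x\|$ on $\mathcal C$, with $c_2$ independent of $g$. Indeed, a limit of the normalized matrices $g$ has the form $\xi^2(x)\otimes\xi^{*2}(y)$ with $y\notin\partial\omega'$, and $\xi^{*2}(y)$ is positive on $\mathcal C$.

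For a unit vector $\mathbf x\in\mathcal K_{T'}^\delta$, (\ref{hinge}) gives
\[c(\chi)w\mathbf x=w\mathbf x+\chi^2\mathbf f(\mathbf x)\mathbf v+O(\chi).\]
If $w$ is long, then $w\mathbf x/\|w\|$ is close to a vector in $\xi^2(\partial\omega')$ of norm bounded below. If $w$ is bounded, then $w\mathbf x$ is negligible compared with $\chi^2$. The two main terms lie in a proper cone, so they cannot cancel. Hence, as $\lambda\to\infty$, the vector $c(\chi)w\mathbf x$ has norm comparable to $\|w\|+\chi^2$ and its direction approaches $\mathcal C$, uniformly in $w$ and $\mathbf x$. For large $\lambda$ we conclude that
\[G\,\mathcal K_{T'}^\delta\subset\mathcal K_T^{\delta/2},\qquad\|G\mathbf x\|\geq c_3\|G\|\|\mathbf x\|\quad(\mathbf x\in\mathcal K_{T'}^\delta).\]

Fix such a $\lambda$. Strict invariance of the cones gives $\frac{\sigma_1}{\sigma_2}(G_1\cdots G_k)\geq ce^{ck}$ for some $c>0$; see \cite{BG}. Next, $\|G_1\cdots G_k\|\geq c_3^k\prod\|G_j\|$, each $\|G_j\|$ is comparable to $\|g_j\|\|w_j\|$, and the norm on $\wedge^2E$ is submultiplicative. Since the pieces are $1$-Anosov, the same ratio is at least $C^{-k}\exp\big(c\sum(|g_j|+|w_j|)\big)$, for some $C$ and a smaller $c$. A weighted geometric mean of the two bounds grows exponentially in $k+\sum(|g_j|+|w_j|)$, and this sum bounds $|\gamma|_\Pi$ up to a constant factor.
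\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Given a page of sign $\pm$ and $\zeta\in V^\pm$, we can bend $\rho$ by replacing its factor $c(\chi)$ with $c(\chi)\exp\zeta$. Doing this for all pages at once gives an analytic family of representations of $\Pi$. Call the tangent cocycles \emph{bending cocycles}. They can be taken to vanish on the walls. Bending the pages $(v,\pm)$ produces, on the links of $Q_i$ at $v$, all the elements of $\mathcal N$, once the factor $c(\chi)^{-1}$ is removed from their values. Bending an output page produces the cocycle whose value on the vertical edge at $v$ is the parallel transport of $\zeta$ to $v$.

\begin{proposition}\label{linear}
We have $H^0(F,V)=0$. For every class $\Theta\in H^1(F,V)$, the sequence $(\phi^*)^k\Theta$ converges to the class of a bending cocycle.
\end{proposition}

\begin{proof}
Represent the class by a $1$-cocycle $\Theta$ on $Z$, with $\Theta(ee')=\Theta(e)+\rho(e)\Theta(e')$. We must show that, after subtracting a coboundary, its values converge to those of a bending cocycle as the height tends to infinity. All statements below concern sufficiently large heights. Suppose that an arc or a link starts in a page with address $\chi$. Its term in the relation of a cell is then the corresponding term of the weight, with the value $c(\chi)\Theta(\cdot)$.

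\smallskip\noindent\emph{Step 1: $\Theta$ becomes polynomial on the walls.}
Let $e$ be an edge of a wall, with symbol $s$, from $v$ to $v'$, starting at height $N$. The cell with top $e$ expresses $\Theta(e)$ as a sum over two vertical edges, the links of $P_s$, and its arcs. The values on the links form a test which vanishes on arcs. By Proposition \ref{relators}(2), the vertical edges and the links together contribute $s\psi(v')-\psi(v)$, for a $0$-cochain $\psi$ that does not depend on $e$.

The value of $\Theta$ on an arc depends only on that arc and its height, because all pages of a wall are identified in $\Sigma$. So the arcs contribute a polynomial of degree at most $4$ in the addresses of $v$ and $v'$, whose coefficients depend only on $s$ and $N$. Subtract the coboundary of $\psi$. Then $\Theta(e)$ equals this polynomial.

Now sum these values along a word (\ref{word}) of height $0$. Addresses are affine functions of the exponent vector, and the labels are products of powers of unipotent matrices. So the sum is a polynomial of degree at most $D$ in the exponents of the six labels. This polynomial depends only on the underlying arc of the graph and on $N$.

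\smallskip\noindent\emph{Step 2: $\Theta$ vanishes on the walls.}
All arcs of the routes $P_s$ have height $0$. By Step 1, the values on the arcs and links of the cell with top $e$ now come from a test. Its restriction to either copy of $Q_i$ depends only on the corresponding end of $e$. By Proposition \ref{relators}(2) again, $\Theta$ is a coboundary on the walls. Subtract this coboundary.

\smallskip\noindent\emph{Step 3: the links.}
Fix a vertex $v$ of a wall. The cells whose tops are the links of $Q_i$ at $v$ say that the values on these links at height $N+1$ are obtained from those at height $N$ by applying $\mathsf A$. By Proposition \ref{relators}(3), the values converge to an element of $\mathcal N$. After subtracting a bending cocycle, we may assume that they tend to zero, for every $v$. The value on a bridge then satisfies a contracting linear recurrence with an error tending to zero. So it tends to zero too.

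\smallskip\noindent\emph{Step 4: the vertical edges.}
Form the cochain $\psi$ of Step 1 for the present $\Theta$. Since $\Theta$ vanishes on the walls, $\psi$ is parallel along them. By Proposition \ref{relators}(5), its values at $o^\pm$ lie in $V^\pm$. Each wall is connected, contains a loop of height $1$, and has values in $\SL(W^\pm)$ between feet. So $\psi$ takes a single value in $V^\pm$ at all high feet of a given wall. The value of $\Theta$ on the vertical edge at $v$ is $-\psi(v)$ plus a linear function of the values on links, and the latter tend to zero. Hence $\Theta$ converges to a bending cocycle of the output pages.

\smallskip
Finally, a parallel section over $Z$ is, by the same argument, constant with a value in $V^\pm$ on the high feet of each wall. Read in the pages at one vertex, these two values agree across $\ell_*$, and they are then fixed by the whole holonomy group of $Q_i$. So they are zero, and $H^0(F,V)=0$.
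\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $H^0(F,V)=0$, the group $F$ is non-abelian, and the conjugation orbit of $\rho|_F$ in the manifold $\Hom(F,\SL_n(\C))$ has full dimension. Take a small transversal $\mathcal S$ to this orbit. Its tangent space at $\rho|_F$ is $H^1(F,V\otimes\C)$. The map $\rho'\mapsto\rho(t)^{-1}(\rho'\circ\phi)\rho(t)$, followed by conjugation back into $\mathcal S$ by an element near the identity, is an analytic germ $\Phi$ of $\mathcal S$. It fixes $\rho|_F$, and its derivative there is $\phi^*$.

The bent representations, with complex parameters, extend to $\Pi$, so they give fixed points of $\Phi$. Thus $\Phi$ fixes pointwise a submanifold tangent to the space of bending classes. By Proposition \ref{linear}, the other eigenvalues of $\phi^*$ have modulus less than $1$. In suitable coordinates this submanifold is $\{y=0\}$, and $(x',y')=\Phi(x,y)$ satisfies $|y'|\leq\theta|y|$ and $|x'-x|\leq C|y|$, with $\theta<1$. So orbits that start close to $\rho|_F$ remain close to it.

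Consequently, for every $\rho'$ close enough to $\rho|_F$, there are representations $\rho'_0=\rho',\rho'_1,\rho'_2,\dots$ of $F$ and matrices $g_0,g_1,\dots$ with
\[\rho'_k\circ\phi=g_k\,\rho'_{k+1}\,g_k^{-1},\]
where all $\rho'_k$ are as close as we like to $\rho|_F$, and all $g_k$ are as close as we like to $\rho(t)$. Define $\mathsf R:\Pi^+\to\SL_n(\C)$ by $\mathsf R(\gamma t^k)=\rho'(\gamma)g_0\cdots g_{k-1}$. For $x\in Ft^k$ and $\gamma\in F$ we have
\[\mathsf R(x\gamma)=\mathsf R(x)\rho'_k(\gamma),\qquad\mathsf R(xt)=\mathsf R(x)g_k.\]

Two points of $\Pi^+$ at distance at most $A$ in $\Pi$ are joined in $\Pi^+$ by a path of bounded length. Indeed, at heights above $A$ a geodesic will do, and the remaining pairs are finite in number modulo $F$. For such pairs, $\mathsf R(x)^{-1}\mathsf R(y)$ is therefore uniformly close to $\rho(x^{-1}y)$. By Proposition \ref{free}, each $\gamma\in F$ is joined to the identity by a uniform quasi-geodesic of $\Pi$ that lies in $\Pi^+$. Proposition \ref{Anosov} and Lemma \ref{LG} now give a neighborhood $\Omega$ of $\rho|_F$ and constants $c,C>0$ such that
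\begin{equation}\label{twosided}
ce^{c|\gamma|_\Pi}\leq\frac{\sigma_1}{\sigma_2}(\rho'(\gamma))\leq\frac{\sigma_1}{\sigma_n}(\rho'(\gamma))\leq Ce^{C|\gamma|_\Pi}\qquad(\rho'\in\Omega,\ \gamma\in F).
\end{equation}

The lower bound shows that $\rho'$ is discrete with finite kernel, and hence faithful. The conjugates $t^kFt^{-k}$ are infinite and nested, and the cosets $t^kF$ are distinct. A quasiconvex subgroup of a hyperbolic group has finite height \cite{GMRS}, so $F$ is distorted in $\Pi$. By the upper bound in (\ref{twosided}), $\rho'$ is not a quasi-isometric embedding. Anosov representations are quasi-isometric embeddings and $\Omega$ is open, so $\Omega$ misses their closure.
\end{proof}

\section{Proof of Theorem \ref{product}}\label{proofproduct}

By Mitra's theorem \cite{Mitra}, the inclusion $F\to\Pi$ extends continuously to a map $\partial F\to\partial\Pi$. Fix a basis $x_1,x_2,\dots$ of $F$. Let $\mathcal L$ be the set of bi-infinite geodesics of $F$ whose two ends have the same image. It is closed and $F$-invariant. It contains no periodic line, because every non-trivial element of $F$ has two fixed points in $\partial\Pi$. By compactness, there is $M\geq2$ such that no line of $\mathcal L$ contains $x_1^{\pm M}$ or $x_2^{\pm M}$.

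For $j=1,2$ define an automorphism $\beta_j$ of $F$ by
\[\beta_j(x_j)=x_j,\qquad\beta_j(x_l)=x_j^{4Ml}\,x_l\,x_j^{-4Ml-2M}\quad(l\neq j).\]

\begin{claim}\label{disjoint}
The sets $\beta_1\mathcal L$ and $\beta_2\mathcal L$ are disjoint.
\end{claim}

\begin{proof}
Consider a subword $y\,x_j^k\,y'$ of a line of $\mathcal L$, where $y,y'$ are letters other than $x_j^{\pm1}$ and $|k|<M$. In the image under $\beta_j$, the exponent of $x_j$ between $y$ and $y'$ is $k\neq0$ if $y'=y^{-1}$. Otherwise it has absolute value greater than $M$. So a line of $\beta_j\mathcal L$ never has two consecutive letters other than $x_j^{\pm1}$.

A common line must therefore alternate between $x_1^{\pm1}$ and $x_2^{\pm1}$. Since all its exponents are $\pm1$, we always have $y'=y^{-1}$, for both values of $j$. So the line is the axis of a commutator of $x_1$ and $x_2$. Then $\mathcal L$ contains a periodic line, which is a contradiction.
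\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Put $\psi_j=\beta_j^{-1}$. There is $R_1$ with the following property. If $w$ is a vertex of a geodesic $[x,y]$ of $F$, at distance at least $R_1$ from its ends, then for some $j$ the point $\psi_j(w)$ lies within $R_1$ of a geodesic of $\Pi$ from $\psi_j(x)$ to $\psi_j(y)$. Otherwise we could translate $w$ to the identity and pass to a limit. By continuity of the boundary map, the limiting line would lie in $\beta_1\mathcal L\cap\beta_2\mathcal L$, contradicting Claim \ref{disjoint}.

The $R_1$-neighborhood of a geodesic of length $N$ in $\Pi$ has $O(N+1)$ points. Counting the vertices of $[1,\gamma]$ gives
\[|\gamma|_F\leq C\big(|\psi_1(\gamma)|_\Pi+|\psi_2(\gamma)|_\Pi+1\big).\]
Together with (\ref{twosided}), this shows that $(\rho'\circ\psi_1,\rho''\circ\psi_2)$ is a quasi-isometric embedding for all $\rho',\rho''\in\Omega$. These pairs form an open neighborhood of the real representation $(\rho\circ\psi_1,\rho\circ\psi_2)$. If one of them were Anosov with respect to a proper parabolic subgroup of the product, then one of its two factors would be Anosov. Theorem \ref{main} excludes this.
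\end{proof}

\appendix
\section{Technical lemmas}

\begin{proof}[Proof of Lemma \ref{generic}]
Let $\mathbb F\subset\mathbb F'$ be number fields with $d=[\mathbb F':\mathbb F]$. Let $\mathcal X$ be an affine space or $\SL_m$, and let $\mathcal P$ be an $\mathbb F$-subspace of $\mathbb F'[\mathcal X]$ of dimension at most $d$. The points $x\in\mathcal X(\mathbb F')$ at which evaluation is injective on $\mathcal P$ form a Zariski open set, since injectivity is a rank condition.

This set is non-empty. Indeed, a non-zero $P\in\mathcal P$ has $d$ non-zero conjugates over $\mathbb F$. So the pairs $([P],x)$ with $P(x)=0$ lie in an $\mathbb F$-variety of dimension at most
\[\dim\mathcal P-1+d(\dim\mathcal X-1)<d\dim\mathcal X.\]
On the other hand, $\mathcal X(\mathbb F')$ is dense in the restriction of scalars to $\mathbb F$, which has dimension $d\dim\mathcal X$.

For (1), apply this to $K_i\subset K_0K_i$. Invariance is clear. The three expressions are polynomials in $p$ over $K_i$ of degree at most $m$, and the first two are evidently non-zero. Suppose that the third vanished identically. The pairs $(px,yp^{-1})$ are Zariski dense among all pairs with the same value of $y(x)$, so $g$ would be scalar.

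For (2), apply the same fact to $K_0K_i\subset K_0K_1K_2$, adding one label at a time. Take for $\mathcal P$ the polynomials of degree at most $6m^2$ in the new label and in five old ones, evaluated at the old ones. There are at most $4^{6m^2}$ monomials. A non-zero polynomial stays non-zero after this evaluation, because the old family is generic. Finally, the integer exponent vectors are Zariski dense.
\end{proof}

\begin{proof}[Proof of Lemma \ref{algebra}]
(1) The $\Q$-span $\Q\mathcal A$ is the image of the group algebra in a rational representation of a semisimple $\Q$-group. So it is a finite-dimensional semisimple algebra. It has no trivial quotient module, because $V$ has no invariant vectors. Hence it is spanned by the image $\mathcal I$ of the augmentation ideal.

The values of a polynomial map on $\Q$ which vanishes at $0$ generate a $\Q$-vector space as an additive group; this follows by taking finite differences and inducting on the degree. Apply it to $x\mapsto\mathsf e_{pq}(xy)-1$, for $y\in K$. These elements generate $\mathcal I$ as an ideal of $\mathcal A$. So $\mathcal I$ is a $\Q$-vector space, and $\mathcal I=\mathcal A=\Q\mathcal A$.

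Let $\mathcal U$ be non-empty and Zariski open. Every element of $\SL_m(K)$ is $g(0)$ for a polynomial curve $g$, a product of elementary matrices, with $g(1)\in\mathcal U$. Then $g(N)\in\mathcal U$ for all large integers $N$, and $g(0)$ is an integer combination of such values in $\End(V)$.

(2) The equality $\mathcal I=\mathcal A$ says that $H_0$ vanishes. Let $V'$ be $V$ or the $\Q$-dual of $\mathcal A$, and let $\Gamma=\SL_m(\mathcal O_K)$. Then $H^1(\Gamma,V')=0$ \cite[\S16]{BMS}, \cite[Ch.~IX]{Margulis}. Suppose that a cocycle $\Theta$ of $\Lambda$ vanishes on $\Gamma$. For $g\in\Lambda$, the vector $\Theta(g)$ is fixed by the Zariski dense group $\Gamma\cap g\Gamma g^{-1}$, so it is zero. Thus $H^1(\Lambda,V')=0$. The statement about $H_1$ follows by duality.

(3) The closure is a ring which contains all real elementary matrices, so it contains $\SL_m(\Q)$. By (1) it contains the real span of $\SL_m(\Q)$, and this span is $\End(V_1)\oplus\End(V_2)$.
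\end{proof}

\end{document}
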